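\documentclass[oneside,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\newcommand{\bR}{\mathbb R}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\sw}{\mathsf w}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sG}{\mathsf G}
\newcommand{\sD}{\mathsf D}
\newcommand{\sA}{\mathsf A}
\newcommand{\sM}{\mathsf M}
\newcommand{\sr}{\mathsf r}
\newcommand{\su}{\mathsf u}
\newcommand{\sz}{\mathsf z}
\newcommand{\sbm}{\mathsf b}
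\newcommand{\fs}{\mathfrak s}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sym}{sym}

\begin{document}
\title[Training dynamics of extensive-width quadratic networks]{Training dynamics of extensive-width quadratic networks:\\ Gaussian equivalence and the failure of posterior sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a two-layer network with quadratic activation, input dimension $d$ and width proportional to $d$, trained by least squares on order $d^2$ Gaussian samples. We show that its Langevin dynamics converges, on every bounded time interval, to the solution of a system of mean-field equations driven by free semicircular processes. The same holds for gradient flow throughout the lifespan of these equations. The limit is unchanged when the rank-one measurements are replaced by GOE matrices. Both the equations and this equivalence were predicted by Martin, Biroli and Bach. We also disprove, for gradient flow, the conjecture of Maillard, Troiani, Martin, Krzakala and Zdeborov\'a that noiseless training from a random initialization samples the posterior. At small sample ratio the two laws are asymptotically singular, and averaging over initializations does not attain the Bayes risk.
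\end{abstract}
\maketitle

\section{Introduction}
High-dimensional diffusions with random coefficients are often described by an effective process with Gaussian noise and memory, whose kernels are determined self-consistently. Such dynamical mean-field limits have been established for spin glasses \cite{BG97,BDG06} and for the training of networks with a bounded number of hidden units \cite{CCM21,GTMKZ24}. When the number of hidden units is proportional to the input dimension, the effective process is itself a large matrix, and much less is known.

The basic model in this regime is the two-layer network with quadratic activation, or equivalently factorized matrix sensing at extensive rank. Its Bayes-optimal error was computed in \cite{MTMKZ24,XMZK25}, and its regularized empirical risk minimizers in \cite{ETZK25}. Message passing algorithms for a surrogate model with GOE measurements are covered by \cite{BMN20}, and Nguyen, Lu and Sen \cite{NLS26} recently proved universality of message passing for the actual rank-one measurements. In continuous time, gradient flow has been solved for the related denoising problem, which has no measurement operator \cite{BoMa23}.

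We address two questions about the training dynamics of this model. First, Martin, Biroli and Bach \cite{MBB26} derived mean-field equations for the GOE surrogate by a non-rigorous saddle point calculation, and conjectured that these also govern the quadratic network. Second, Maillard et al.\ \cite{MTMKZ24} found numerically that, without label noise, gradient descent started from the prior has about twice the Bayes-optimal error, while its average over initializations appears to be optimal. They conjectured that gradient descent samples the posterior, as it does in a linear model with Gaussian prior.

The usual passage from discrete to continuous time, as in \cite{CCM21}, needs a drift that is Lipschitz uniformly in $d$. Here the drift is cubic. Its Lipschitz constant involves the operator norm of a residual-weighted sum of measurement matrices, and a bound on the loss controls this norm only up to a factor $\sqrt d$. The second question has the further difficulty that time is sent to infinity before the dimension.

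In this paper we prove the predictions of \cite{MBB26} for the square loss, and show that the conjecture of \cite{MTMKZ24} fails for gradient flow.

\subsection{Setup: quadratic networks of extensive width}
Let $m/d\to\kappa\in(0,\infty)$ and $n/d^2\to\alpha\in(0,\infty)$ as $d\to\infty$. The symmetric $d\times d$ matrices $X_1,\ldots,X_n$ are i.i.d.\ from one of two ensembles:
\[
X_k=d^{-1/2}(x_kx_k^T-I),\quad x_k\sim\mathcal N(0,I_d),\qquad\text{or}\qquad X_k\sim\mathrm{GOE},\quad \bE (X_k)_{ij}^2=(1+\delta_{ij})/d\,.
\]
For $W\in\bR^{d\times m}$ and the first ensemble, $\Tr(X_kWW^T)$ is the output on $x_k$ of a network with centered quadratic activation. The labels are $z_k=\varphi(\Tr X_kZ_*,\varepsilon_k)$. Here $Z_*$ is a symmetric teacher matrix, the $\varepsilon_k$ are independent standard Gaussians, and $\varphi$ is continuous and of polynomial growth.

Write $\tau=d^{-1}\Tr$. For matrices, $\|M\|_p$ is the Schatten norm with respect to $\tau$, and $\|M\|$ is the operator norm. On $\bR^n$, the inner product and the norms $\|u\|_p$ refer to the uniform probability measure. The measurement operator and its adjoint are then
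\[
AM=(\Tr X_kM)_{k\le n}\,,\qquad A^*u=\frac dn\sum_{k\le n}u_kX_k\,.
\]
Fix $\lambda\ge0$ and $\beta\in(0,\infty]$, and let $\sqrt d\,b_t$ be a standard Brownian motion in $\bR^{d\times m}$, independent of the data. We study
\begin{equation}\label{eq:sde}
dW_t=-(G_t+\lambda)W_t\,dt+\beta^{-1/2}db_t\,,\qquad Z_t=W_tW_t^T,\quad r_t=AZ_t-z,\quad G_t=A^*r_t\,.
\end{equation}
This is the Langevin dynamics for the square loss with weight decay. It is gradient flow when $\beta=\infty$.

\begin{hypothesis}\label{hyp}
The pair $(W_0,Z_*)$ is independent of $(X_k,\varepsilon_k)_k$ and $b$. There is a constant $C$ such that $\|W_0\|+\|Z_*\|\le C$ with high probability, and the normalized trace of every word in $Z_0,Z_*$ converges in probability to a constant.
\end{hypothesis}

\noindent\textbf{Notational comment.} With high probability (w.h.p.) means with probability tending to one. We write $\{M,M'\}=MM'+M'M$ and $\sym M=(M+M^T)/2$. We regard $d\times d$ and $d\times m$ matrices as the two upper blocks of a square matrix of size $d+m$, keeping $\tau=d^{-1}\Tr$, and denote by $p$ the projection on the first $d$ coordinates. Limiting objects are set in sans serif.

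\subsection{Main results}
The limit is described in the language of free probability, for which see \cite{MS17}. Let $\cK$ be a separable infinite-dimensional real Hilbert space. Let $(\cM,\tau)$ be the von Neumann algebra with faithful trace generated by the limits $p,\sw_0,\sZ_*$ of $p,W_0,Z_*$, and by a semicircular family $S(f)$, $f\in L^2(\bR_+)\oplus\cK$, free from them. We normalize so that $\tau(p)=1$ and, for every word $F$,
\begin{equation}\label{eq:SD}
\tau(S(f)F)=\sum_{F=F_1S(f')F_2}\langle f,f'\rangle\,\tau(F_1)\,\tau(F_2)\,.
\end{equation}
Set $\sbm_t=pS(\one_{[0,t]})(1-p)$ and $\fs(f)=pS(f)p$ for $f\in\cK$. These are the limits of $b_t$ and of a GOE matrix multiplied by $\|f\|$. In particular $\|\fs(f)\|=2\|f\|$.

For $\eta_*\sim\mathcal N(0,2\tau(\sZ_*^2))$ independent of a standard Gaussian $\varepsilon$, let $\rho\eta_*$ be the orthogonal projection of $\sz=\varphi(\eta_*,\varepsilon)$ on $\eta_*$, and put $\sigma^2=\bE(\sz-\rho\eta_*)^2$. With $\sZ_t=\sw_t\sw_t^*$ and $\sD_t=\sZ_t-\rho\sZ_*$, the mean-field equations are
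\begin{align}
&\sw_t=\sw_0-\int_0^t(\sG_s+\lambda)\sw_s\,ds+\beta^{-1/2}\sbm_t\,,\label{eq:mf1}\\
&\sG_t+\frac1\alpha\int_0^t\chi(t,s)\sG_s\,ds=2\sD_t+\alpha^{-1/2}\fs(\su_t)\,,\qquad\langle\su_t,\su_s\rangle=2\tau(\sD_t\sD_s)+\sigma^2\,.\label{eq:mf2}
\end{align}
The scalar $\chi(t,s)$ is the trace of the response of $-\sZ_t$ to an impulse added to $\sG$ at time $s$. To define it, let $\cM$ act on the projective tensor product $\cM\hat\otimes\cM$ by $a(x\otimes y)a'=ax\otimes ya'$, and set $(x\otimes y)^\dagger=y^*\otimes x^*$. For $s\le t$ we require
\begin{equation}\label{eq:mf3}
\begin{gathered}
V_{t,s}=p\otimes\sw_s-\int_s^t\big[(\sG_{t'}+\lambda)V_{t',s}+\Gamma_{t',s}\sw_{t'}\big]dt'\,,\qquad K_{t,s}=V_{t,s}\sw_t^*+(V_{t,s}\sw_t^*)^\dagger\,,\\
\Gamma_{t,s}+\frac1\alpha\int_s^t\chi(t,t')\Gamma_{t',s}\,dt'=2K_{t,s}\,,\qquad\chi(t,s)=(\tau\otimes\tau)K_{t,s}\,.
\end{gathered}
\end{equation}
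A \emph{solution} on $[0,T]$ is a norm-continuous family $(\sw,\sG,\su,V,\Gamma)$ satisfying \eqref{eq:mf1}--\eqref{eq:mf3}, with $\su_t\in\cK$. Given a solution, define $\sr_t\in\cK$ by $\sr_t+\alpha^{-1}\int_0^t\chi(t,s)\sr_s\,ds=\su_t$. If $R$ is the resolvent kernel of this Volterra equation, then
\begin{equation}\label{eq:resolved}
\sG_t=\xi_t+2\sD_t+2\int_0^tR(t,s)\sD_s\,ds\,,\qquad\xi_t=\alpha^{-1/2}\fs(\sr_t)\,.
\end{equation}
This is the form predicted in \cite{MBB26}, with a semicircular process in place of their Gaussian matrix process.

\begin{maintheorem}\label{thm:limit}
Assume Hypothesis~\ref{hyp} and consider a solution of \eqref{eq:mf1}--\eqref{eq:mf3} on $[0,T]$. For either ensemble, in probability,
\[
\sup_{s,t\in[0,T]\cup\{*\}}\big|\tau(Z_sZ_t)-\tau(\sZ_s\sZ_t)\big|\to0\,,\qquad\sup_{t\le T}\big|\,\|r_t\|_2-\|\sr_t\|\,\big|\to0\,.
\]
Moreover, $\tau(f_1(Z_{t_1})\cdots f_j(Z_{t_j}))\to\tau(f_1(\sZ_{t_1})\cdots f_j(\sZ_{t_j}))$ in probability, for all $t_i\in[0,T]\cup\{*\}$ and all bounded Lipschitz $f_i$ vanishing at $0$.
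\end{maintheorem}

The test error, training loss and spectrum thus have deterministic limits. It also follows that the joint law of $(\sZ_t)$ and $\sZ_*$ is the same for all solutions. Let $T_*$ be the supremum of those $T$ for which a solution exists.

\begin{maintheorem}\label{thm:exist}
Under Hypothesis~\ref{hyp}, $T_*>0$. If $\beta<\infty$, then $T_*=\infty$.
\end{maintheorem}

Together, these results give the Gaussian equivalence conjectured in \cite{MBB26}.

\begin{maincor}
The observables of Theorem~\ref{thm:limit} have the same limits for the quadratic network and for GOE measurements. This holds for every $T<\infty$ when $\beta<\infty$, and for every $T<T_*$ when $\beta=\infty$.
\end{maincor}

Our last result is set in the model of \cite{MTMKZ24}, whose activation is not centered. Let $W_*,W_0\in\bR^{d\times m}$ have independent $\mathcal N(0,1/m)$ entries and let $Z_*=W_*W_*^T$. The \emph{data} are the pairs $(x_k,x_k^TZ_*x_k)_{k\le n}$. Run gradient flow from $W_0$ on
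\begin{equation}\label{eq:uncentered}
\sum_{k\le n}\big(x_k^TWW^Tx_k-x_k^TZ_*x_k\big)^2\,.
\end{equation}
For $n\ge d$ this is almost surely a coercive polynomial, so the flow has a limit $W_\infty$ by \L ojasiewicz's theorem. Put $Z_\infty=W_\infty W_\infty^T$.

\begin{maintheorem}\label{thm:posterior}
For every $\kappa>0$ there is $\alpha_0>0$ such that the following holds for $0<\alpha<\alpha_0$. The total variation distance between the conditional laws of $Z_\infty$ and of $Z_*$ given the data tends to one in probability. Further, the averaged estimator $\bar Z=\bE[Z_\infty\mid\mathrm{data}]$ and the Bayes estimator $\hat Z=\bE[Z_*\mid\mathrm{data}]$ satisfy
\[
\liminf_{d\to\infty}\Big(\bE\|\bar Z-Z_*\|_2^2-\bE\|\hat Z-Z_*\|_2^2\Big)\ge\frac{\alpha^2}{2\kappa^2}\,.
\]
\end{maintheorem}

\begin{rem}
We do not know whether $T_*$ can be finite when $\beta=\infty$, and we do not treat the other losses or the long-time predictions of \cite{MBB26}. Theorem~\ref{thm:posterior} does not depend on the value of $T_*$. It concerns gradient descent in the limit of vanishing step size.
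\end{rem}

\subsection{Proof strategy}
In Section~\ref{sec:poly} we treat matrices built from finitely many sums, products and applications of $A$ and $A^*$. We compare the two ensembles by expanding into monomials in the disorder and matching its first two moments, as was done in \cite{BLM15} for message passing and in \cite{DG21} for linearly coupled diffusions. The entries of $X_k$ are dependent, so the count is made with cumulants and Euler's formula. The limit is identified by Gaussian conditioning \cite{Bol14,BM11} and has the form familiar from tensor programs \cite{Yang20}. This step overlaps with the discrete-time theory of \cite{BMN20,NLS26}; we prove the version that we need.

In Section~\ref{sec:conv} we use such matrices to build an approximate solution of \eqref{eq:sde} with bounded operator norm. A weak--strong estimate, in the spirit of \cite{Daf79}, shows that $W_t$ stays close to it. The cubic terms are absorbed by the convexity of the loss in $WW^T$, so no operator norm bound on $W_t$ or $G_t$ is required. In Section~\ref{sec:exist} we solve the limit equations. At positive temperature, integration by parts against the thermal noise bounds $\chi$ a priori (compare the response bound in \cite{BDG06}), and this rules out blow-up.

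Theorem~\ref{thm:posterior} is proved in Section~\ref{sec:post}. Informally, for small $\alpha$ both estimators perturb the identity in the direction of a small matrix $H$ built from the data. Tilting a Gaussian prior gives $(I-H)^{-1}$, whereas the flow gives $e^H$. The quadratic terms differ by a factor of two, and we exhibit a statistic that detects this.

\section{Universality of polynomial observables}\label{sec:poly}
In this section we compute the limit of every polynomial observable and show that it does not depend on the ensemble.

\subsection{Main result on polynomial expressions}
The \emph{expressions} form the smallest family of matrices and vectors that contains $I,p,W_0,Z_*,b_t$ for $t\ge0$, as well as $\one$ and $(\varepsilon_k)_k$, and is closed under the following operations: real linear combinations, matrix products, transposes, entrywise products of vectors, $A$ and $A^*$. We call the starting elements the \emph{base}. On a general matrix, $A$ acts through $\sym(pMp)$.

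Let $\Omega$ be the probability space of $\varepsilon$ and an independent standard Gaussian sequence. Let $\mathcal H$ be the self-adjoint part of $L^2(p\cM p)$, and fix an isometry $\fg$ of $\mathcal H$ into the closed span of that sequence. Identify $\cK$ with $L^2(\Omega)$ by an arbitrary unitary map, so that $\fs:L^2(\Omega)\to\mathcal H$ is an isometry. Define
\begin{equation}\label{eq:model}
\sA=\sqrt2\,\fg+\alpha^{-1/2}\fs^*\,,\qquad\sA^*=\sqrt2\,\fg^*+\alpha^{-1/2}\fs\,.
\end{equation}
The \emph{value} of an expression is obtained by using $\sA,\sA^*$ in place of $A,A^*$, and the limits of the base in place of the base.

\begin{prop}\label{prop:poly}
Assume Hypothesis~\ref{hyp}. For either ensemble, if the matrix and vector expressions $M,u$ have values $\sM,\su$, then $\tau(M)\to\tau(\sM)$ and $\langle u,\one\rangle\to\bE\su$ in probability.
\end{prop}

We first record bounds on $A$. For inequalities similar to \eqref{eq:lower}, see \cite{KRT17}.

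\begin{lem}\label{lem:A}
For either ensemble, w.h.p.\ $\|A\|+\|A^*\one\|\le C(1+\alpha^{-1/2})$, with $C$ universal. Further, there is a tight sequence of random variables $C_d$ such that
\begin{equation}\label{eq:lower}
\|M\|_2\le C_d\big(\|AM\|_2+\|M\|_1\big)\qquad\text{for all symmetric }M\in\bR^{d\times d}\,.
\end{equation}
\end{lem}
\begin{proof}
We use \cite[Theorem 1 and Remark 2]{ALPTa}. Suppose that $n$ independent vectors in $\bR^D$ have uniformly sub-exponential one-dimensional marginals, and that they all have length $O(\sqrt D)$ outside an event of probability $e^{-\sqrt D}$. Then the matrix with these columns has norm $O(\sqrt D+\sqrt n)$ w.h.p. This applies to $\sqrt dX_k$ with $D=d(d+1)/2$, since the marginals are Gaussian chaoses of degree at most two and variance two. The bound on $\|A\|$ follows.

For any $e\in\{\pm1\}^n$ and unit vector $v$, Bernstein's inequality gives
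\[
\bP\big(|v^T(A^*e)v|>y\big)\le2\exp\big(-c\min(y^2n/d,\,yn/\sqrt d)\big)\,.
\]
By a union bound over a $\frac14$-net, $\|A^*e\|\le C\alpha^{-1/2}$ both w.h.p.\ and, for large $d$, in expectation. Taking $e$ uniformly random, symmetrization and contraction give
\[
\bE\sup_{\|M\|_1\le1}\big|\,\|AM\|_1-\bE|\Tr X_1M|\,\big|\le4\,\bE\|A^*e\|\,.
\]
Since $\bE|\Tr X_1M|\ge c\|M\|_2$ by hypercontractivity, we obtain \eqref{eq:lower}.
\end{proof}

\subsection{Matching the moments of the two ensembles}
\begin{lem}\label{lem:match}
Let $\Phi$ be a product of factors $\tau(M)$ and $\langle u,\one\rangle$, where $M,u$ are expressions. Condition on the base matrices that occur in $\Phi$, and suppose that their norms are at most $L$. Then $\bE\Phi=O(1)$ for both ensembles, and the two expectations differ by $O(d^{-1/2})$. The constants depend only on $L,\alpha,\kappa$ and the form of $\Phi$.
\end{lem}
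\begin{proof}
Suppose that there are $q$ factors. Unfolding the definitions writes $\Phi$ as a finite linear combination of terms indexed by forests with $q$ trees. A \emph{trace vertex} comes from $\tau$ or from an occurrence of $A$, and carries the trace of a word in the $X_k$ and the base matrices. A \emph{sample vertex} comes from $\langle\cdot,\one\rangle$ or from an occurrence of $A^*$, and carries a summation index $k\le n$ and a power of $\varepsilon_k$. Each letter $X_k$ is an edge, joining the trace in which it is written to the sample vertex that supplies its index. With $t$ trace vertices and $v$ sample vertices there are $\ell=t+v-q$ letters, and the normalizing factors multiply to $O(d^{-q-v})$.

Partition the sample vertices into $b$ \emph{blocks} of equal index. There are $O(d^{2b})$ choices for the indices. Next expand the expectation over the $X_k$ in cumulants. This partitions the letters into $c$ \emph{groups}, each belonging to one block and containing at least two letters. In the rank-one ensemble, the joint cumulant of $j\ge2$ entries of $X_k$ is $d^{-j/2}$ times a sum of products of Kronecker deltas. The sum runs over the pairings of the $2j$ matrix indices that link the $j$ entries into a single cycle. For the GOE, the cumulant is the same when $j=2$ and vanishes when $j>2$.

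Fix these pairings and sum over the matrix indices. The result is $d^{-\ell/2}$ times a product of $f$ traces of words in the base matrices and their transposes, each of size $O(d)$. These traces are the faces of a possibly non-orientable ribbon graph, whose vertices are the $t$ traces and the $c$ groups and whose edges are the $\ell$ letters. If this graph has $\gamma$ components, Euler's formula gives $t+c-\ell+f\le2\gamma$.

Now form a graph on the $\gamma$ components and the $b$ blocks, with one edge for each group, joining its component to its block. It has as many components as the quotient of the forest by the blocks, hence at most $q$. Thus $\gamma+b-c\le q$, and the exponent of $d$ in our term is at most
\[
-q-v+2b-\tfrac\ell2+f\;\le\;2(\gamma+b-q)-c-\tfrac\ell2\;\le\;c-\tfrac\ell2\,.
\]
The right side is at most $-1/2$ unless all groups are pairs. In that case it is zero, and the term is the same for both ensembles.
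\end{proof}

\subsection{Identifying the limit}
\begin{proof}[Proof of Proposition~\ref{prop:poly}]
By Lemma~\ref{lem:match}, applied to powers of $\tau(M)$ and $\langle u,\one\rangle$, it suffices to treat the GOE. The same lemma shows that every expression is tight in every $L^p$ norm, $p<\infty$. Call two expressions equivalent if they have the same value and their difference tends to zero in $L^2$ in probability. By H\"older's inequality and Lemma~\ref{lem:A}, all our operations preserve equivalence.

We induct on the number of applications of $A$ and $A^*$. We maintain lists of \emph{queries} $M_i=\sym(pM_ip)$ and $u_j$, with \emph{answers} $AM_i$ and $A^*u_j$, which have the following properties.
\begin{enumerate}
\item Each query is a polynomial in the base and the earlier answers. Each expression formed so far is equivalent to a polynomial in the base and the answers.
\item The proposition holds for all such polynomials.
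\item The values $(\sM_i)$ are orthonormal, as are the values $(\su_j)$.
\item All matrix values so far are polynomials in the base and the $\fs(\su_j)$. All vector values so far are polynomials in $\varepsilon$ and the $\fg(\sM_i)$.
\end{enumerate}
For empty lists, (2) follows from Wick's formula for $b_t$. By (4) and \eqref{eq:SD}, $\fs^*$ maps the matrix values so far into the span of $(\su_j)$. By (4) and independence of orthogonal Gaussians, $\fg^*$ maps the vector values so far into the span of $(\sM_i)$.

Suppose that we next apply $A$ to $M$. After subtracting a deterministic combination of the $M_i$, we may assume that $M=\sym(pMp)$ is a polynomial as in (1) and that $\sM$ is orthogonal to all $\sM_i$. If $\sM=0$, then $AM$ is equivalent to zero. Otherwise normalize $\sM$ and add $M$ to the list. Let $P_1,P_2$ be the orthogonal projections on the spans of the earlier $M_i$ and $u_j$. Given the base and the earlier answers, $A$ has the law of
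\[
AP_1+P_2AP_1^\perp+P_2^\perp A'P_1^\perp\,,
\]
where $A'$ is an independent copy of $A$. The Gram matrices of the queries tend to the identity. Hence
\[
AM=\sum_j\langle A^*u_j,M\rangle\,u_j+\sqrt2\,g+o(1)
\]
in every $L^p$, where $g$ is a standard Gaussian vector independent of the past. On the other hand, $\fg^*\su_j\perp\sM$ and $\fs^*\sM\in\operatorname{span}(\su_j)$. So \eqref{eq:model} gives
\[
\sA\sM=\sum_j\langle\sA^*\su_j,\sM\rangle\,\su_j+\sqrt2\,\fg(\sM)\,,
\]
with $\fg(\sM)$ independent of the earlier vector values. Properties (1)--(4) therefore persist, by the law of large numbers.

For a new query $u$, the same argument gives $A^*u=\sum_i\langle AM_i,u\rangle M_i+\alpha^{-1/2}X'+o(1)$, where $X'$ is an independent GOE matrix. The value $\sA^*\su$ satisfies the same formula with $\fs(\su)$ in place of $X'$. By Wick's formula, the joint moments of $X'$ and the earlier matrices converge to those given by \eqref{eq:SD}. This completes the induction.
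\end{proof}

\section{Convergence of the trajectories: Proof of Theorem~\ref{thm:limit}}\label{sec:conv}
Fix a solution on $[0,T]$. We show that it solves \eqref{eq:sde} with $\sA$ in place of $A$. We then approximate it by expressions, and finally compare these with $W_t$.

\subsection{Two identities for the response}
\begin{lem}\label{lem:ibp}
For $t\le T$ we have $\fs^*\sZ_t=-\alpha^{-1/2}\int_0^t\chi(t,s)\sr_s\,ds$. If $\beta<\infty$, then also
\begin{equation}\label{eq:chi}
\int_0^t\chi(t,s)^2ds\le4\beta\sup_{s\le t}\|\sZ_s\|_2^3\,.
\end{equation}
\end{lem}
\begin{proof}
Discretize \eqref{eq:mf1} and \eqref{eq:resolved} with mesh $h$, keeping $R$ and $\xi$ fixed. In this proof a subscript $j$ refers to the scheme at time $jh$, and $\delta_j=\sbm_{(j+1)h}-\sbm_{jh}$. Thus
\[
\sw_{j+1}=\sw_j-h(\sG_j+\lambda)\sw_j+\beta^{-1/2}\delta_j\,,\qquad\sG_j=\xi_j+2\sD_j+2h\sum_{l<j}R(jh,lh)\sD_l\,.
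\]
These are polynomials in the letters $\xi_i,\delta_i,\delta_i^*$ and the initial data. Let $\partial_i$ be the derivation that sends the letter $\xi_i$ to $p\otimes p$ and the other letters to zero. For $j>i$, let $V_{ji},K_{ji},\Gamma_{ji}$ be the images of $\sw_j,\sZ_j,\sG_j$ under $-h^{-1}\partial_i$. By the Leibniz rule,
\begin{gather*}
V_{i+1,i}=p\otimes\sw_i\,,\qquad V_{j+1,i}=V_{ji}-h\big[(\sG_j+\lambda)V_{ji}+\Gamma_{ji}\sw_j\big]\,,\\
K_{ji}=V_{ji}\sw_j^*+(V_{ji}\sw_j^*)^\dagger\,,\qquad\Gamma_{ji}=2K_{ji}+2h\sum_{i<l<j}R(jh,lh)K_{li}\,.
\end{gather*}
This is the Euler scheme for \eqref{eq:mf3}. The vector fields are locally Lipschitz and the forcing is continuous, so both schemes converge uniformly in norm as $h\to0$. In particular, $\chi_{ji}=(\tau\otimes\tau)K_{ji}$ approximates $\chi(jh,ih)$ uniformly.

For $f\in\cK$, \eqref{eq:SD} gives $\tau(\fs(f)\sZ_j)=-\alpha^{-1/2}h\sum_{i<j}\chi_{ji}\langle f,\sr_{ih}\rangle$. Letting $h\to0$ proves the first claim.

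For the second, note that $\xi_i$ and $\delta_i$ enter $\sZ_j$ only through $y=\beta^{-1/2}\delta_i-h\xi_i\sw_i$ and its adjoint. Let $J$ be the sum of $\tau(F_1\sw_i^*)\tau(F_2)$ over all occurrences $F_1y^*F_2$ in $\sZ_j$. Since $\sZ_j$ is self-adjoint and all these traces are real, $\chi_{ji}=2J$. In \eqref{eq:SD}, the letter $\delta_i$ can only be paired with $\delta_i^*$, because $p(1-p)=0$. Therefore
\[
\tau(\delta_i\sw_i^*\sZ_j)=h\beta^{-1/2}J=\tfrac12h\beta^{-1/2}\chi_{ji}\,.
\]
Again by \eqref{eq:SD}, the elements $\delta_i\sw_i^*$ are orthogonal in $L^2$, with squared norms $h\tau(\sZ_i)\le h\|\sZ_i\|_2$. Bessel's inequality yields $h\sum_{i<j}\chi_{ji}^2\le4\beta\max_{i\le j}\|\sZ_i\|_2^3$, and \eqref{eq:chi} follows.
\end{proof}

Realize $\eta_*$ as $\sqrt2\,\fg(\sZ_*)=\sA\sZ_*$. Then $\sz-\rho\eta_*$ is orthogonal to the range of $\fg$, so the path $\sqrt2\,\fg(\sZ_t)-\sz$ has the same inner products as $\su_t$. After enlarging $\cK$ at the outset if necessary, both paths span subspaces of infinite codimension. We may thus choose the identification of $\cK$ with $L^2(\Omega)$ so that
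\begin{equation}\label{eq:u}
\su_t=\sqrt2\,\fg(\sZ_t)-\sz\,.
\end{equation}
The right side of the equation for $\sG_t$ in \eqref{eq:mf2} is then $\sA^*\su_t$. Together with Lemma~\ref{lem:ibp}, this gives
\begin{equation}\label{eq:abstract}
\sG_t=\sA^*\sr_t\,,\qquad\sr_t=\su_t+\alpha^{-1/2}\fs^*\sZ_t=\sA\sZ_t-\sz\,.
\end{equation}

\subsection{A bounded approximate solution}
\begin{lem}\label{lem:approx}
There is a constant $C$ such that, for every $\delta\in(0,1)$, one can find step functions $\hat W_t\in\bR^{d\times m}$ and $\hat G_t=\hat G_t^T\in\bR^{d\times d}$ with the following properties. Set
\[
\tilde W_t=W_0-\int_0^t(\hat G_s+\lambda)\hat W_s\,ds+\beta^{-1/2}b_t\,,\qquad\tilde Z_t=\tilde W_t\tilde W_t^T\,,\qquad e_t=A^*(A\tilde Z_t-z)-\hat G_t\,.
\]
Then w.h.p., for all $t\le T$,
\[
\|\hat W_t\|+\|\hat G_t\|+\|\tilde W_t\|\le C\,,\qquad\|\hat W_t-\tilde W_t\|_2+\|e_t\|_2\le C\delta\,.
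\]
Moreover, each $\tilde W_t$ differs by $o(1)$ in every $L^p$ from an expression whose value has norm at most $C$ and lies within $C\delta$ of $\sw_t$ in $L^2$.
\end{lem}
\begin{proof}
Let $\cP$ be the real $*$-algebra of values of matrix expressions. Let $\pi_L(x)=x\min(1,L|x|^{-1})$. This is the nearest point projection in $L^2$ onto $\{\|x\|\le L\}$, hence a contraction. It maps $\cP$ into its norm closure. So an element of norm at most $L$ that is at $L^2$ distance less than $\delta$ from $\cP$ is at distance less than $\delta$ from an element of $\cP$ of norm at most $L+1$.

Let $\theta(t)$ be the $L^2$ distance from $\sw_t$ to $\cP$. Polynomials in $(\sA\sZ_*,\varepsilon)$ approximate $\sz$ in $L^2$. By the previous paragraph and \eqref{eq:abstract}, each of $\sZ_t$, $\sG_t$ and $\sG_t\sw_t$ is within $C\theta(t)$ of $\cP$. Thus \eqref{eq:mf1} gives $\theta(t)\le C\int_0^t\theta(s)\,ds$, and $\theta\equiv0$.

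We can therefore approximate $\sw_t$ and $\sG_t$ within $\delta$ in $L^2$ by step functions taking values in the corresponding blocks of $\cP$. Their norms are at most some $L$ independent of $\delta$, and the second is self-adjoint. Let $\hat W_t,\hat G_t$ be the images under $\pi_L$ of expressions with these values. By Proposition~\ref{prop:poly}, applying $\pi_L$ changes these expressions by $o(1)$ in every $L^p$.

The empirical law of $(AZ_*,(\varepsilon_k)_k)$ converges in moments to a Gaussian law. Hence the $L^2$ error of a polynomial approximation to $z$ converges to the corresponding error for $\sz$. Proposition~\ref{prop:poly}, Lemma~\ref{lem:A} and \eqref{eq:abstract} now give the claims at any finite set of times. To extend them to all times, take a grid of mesh $\delta^2$ that contains the jump times, and use the standard bounds
\begin{equation}\label{eq:b}
\sup_{t\le T}\|b_t\|\le C\,,\qquad\sup_{|t-s|\le h}\|b_t-b_s\|_2\le C\sqrt h\,,
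\end{equation}
which hold w.h.p.\ for each fixed $h>0$.
\end{proof}

\subsection{Comparing the two trajectories}
Let $F(W)=\frac12\|A(WW^T)-z\|_2^2+\lambda\tau(WW^T)$. Condition on everything except $b$, on the event that $\|A\|$, $\|z\|_2$ and $\|W_0\|$ are bounded. By It\^o's formula, the drift of $\tau(Z_t)$ is $-2\langle r_t,r_t+z\rangle-2\lambda\tau(Z_t)+\beta^{-1}m/d\le C$. Further,
\begin{equation}\label{eq:energy}
dF(W_t)=\big(-2\|(G_t+\lambda)W_t\|_2^2+I_t\big)dt+d\mathcal N_t\,,\qquad|I_t|\le C\big(1+\|r_t\|_2+\tau(Z_t)\big)\,,
\end{equation}
where $\mathcal N$ is a local martingale with $d\langle\mathcal N\rangle_t=4\beta^{-1}d^{-2}\|(G_t+\lambda)W_t\|_2^2\,dt$. By localization and Gronwall's inequality, \eqref{eq:sde} does not explode and
\begin{equation}\label{eq:apriori}
\sup_{t\le T}\bE\big[\tau(Z_t)+\|r_t\|_2^2\big]+\bE\int_0^T\|(G_t+\lambda)W_t\|_2^2\,dt\le C(T)\,.
\end{equation}
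In particular, $\sup_{t\le T}|\mathcal N_t|\to0$ in probability. The constant $C(T)$ is finite for every $T$ and makes no reference to the mean-field solution.

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
At the cost of an arbitrarily small probability, assume that $C_d\le C$ in \eqref{eq:lower}. Take $\tilde W$ from Lemma~\ref{lem:approx}, and put $D=W-\tilde W$ and $E=Z-\tilde Z$. Since $E=DD^T+2\sym(\tilde WD^T)$,
\begin{equation}\label{eq:E}
\sym(WD^T)=E-\sym(\tilde WD^T)\,,\qquad\|E\|_1\le C\|D\|_2+\|D\|_2^2\,.
\end{equation}
The noise cancels in $D$. We have $D_0=0$ and
\[
\dot D=-(\hat G+\lambda)D+(\hat G+\lambda)(\hat W-\tilde W)-(A^*AE+e)W\,.
\]
Take the inner product with $D$, and use \eqref{eq:E} and then \eqref{eq:lower}. This gives
\begin{align*}
\tfrac12\tfrac{d}{dt}\|D\|_2^2&\le-\|AE\|_2^2+C\|AE\|_2\|D\|_2+C\delta\|E\|_2+C\|D\|_2^2+C\delta^2\\
&\le-\tfrac12\|AE\|_2^2+C\|D\|_2^2+C\delta^2\,.
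\end{align*}
By Gronwall's inequality,
\begin{equation}\label{eq:ws}
\sup_{t\le T}\|D_t\|_2^2+\int_0^T\|AE_t\|_2^2\,dt\le C\delta^2\,.
\end{equation}

It remains to bound $E_t$ at every time. We have $F(W)-F(\tilde W)=\tau((\hat G+\lambda+e)E)+\frac12\|AE\|_2^2$. By \eqref{eq:lower}, \eqref{eq:E} and \eqref{eq:ws}, it follows that
\begin{equation}\label{eq:breg}
\big|F(W_t)-F(\tilde W_t)-\tfrac12\|AE_t\|_2^2\big|\le C\delta\big(1+\|AE_t\|_2\big)\,.
\end{equation}
Given $t$, use \eqref{eq:ws} to choose $s\in[t-\delta,t]$ with $\|AE_s\|_2^2\le C\delta$; if $t<\delta$, take $s=0$. By \eqref{eq:energy} and \eqref{eq:ws}, $F(W_t)\le F(W_s)+C\delta+o(1)$. By \eqref{eq:b}, $|F(\tilde W_t)-F(\tilde W_s)|\le C\sqrt\delta$. Applying \eqref{eq:breg} at $s$ and at $t$ gives $\|AE_t\|_2^2\le C\sqrt\delta$. Hence
\[
\sup_{t\le T}\|Z_t-\tilde Z_t\|_2\le C\delta^{1/4}\,.
\]
The observables in the theorem are Lipschitz in the $Z_t$ on bounded subsets of $L^2$. By Proposition~\ref{prop:poly} and Lemma~\ref{lem:approx}, their values on $\tilde Z$ are w.h.p.\ within $C\delta$ of the claimed limits, and by \eqref{eq:b} this is uniform in time. Let $\delta\to0$.
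\end{proof}

\section{Solving the mean-field equations: Proof of Theorem~\ref{thm:exist}}\label{sec:exist}
We first construct a local solution, and then use \eqref{eq:chi} to continue it.

\subsection{Local existence}
Fix $\fg$ and an identification of $\cK$ with $L^2(\Omega)$, and now take \eqref{eq:u} as the definition of $\su_t$. The covariance condition in \eqref{eq:mf2} then holds automatically. Since $\|\fs(\fg\sM)\|=2\|\sM\|_2\le2\|\sM\|$, the element $\fs(\su_t)$ is a locally Lipschitz function of $\sw_t$ in operator norm.

Given $(\sw,V)$ up to time $t$, the kernels $K$ and $\chi$ are known up to time $t$, and $\sG$ and $\Gamma$ solve linear Volterra equations. Their solutions are Lipschitz in $(\sw,V)$ on bounded sets, for the supremum norm up to time $t$. Thus \eqref{eq:mf1} and the first equation of \eqref{eq:mf3} form a causal integral equation for $(\sw_t,\,V_{t,s}-p\otimes\sw_s)$ with locally Lipschitz integrand. Picard iteration gives a solution on a maximal interval $[0,T_1)$ with $T_1>0$. If $T_1<\infty$, then $(\sw,V)$ is unbounded on this interval.

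\subsection{Absence of blow-up at positive temperature}
Suppose that $\beta<\infty$ and $T_1<\infty$. By \eqref{eq:apriori} and \eqref{eq:lower}, there is a constant $C$ such that $\bP(\|Z_t\|_2\le C)\ge\frac12$ for all $t<T_1$ and all large $d$. Theorem~\ref{thm:limit} then gives $\|\sZ_t\|_2\le C$ on $[0,T_1)$. Hence $\|\xi_t\|\le C$ by \eqref{eq:abstract}, and $\int_0^t\chi(t,s)^2ds\le C$ by \eqref{eq:chi}.

The resolvent satisfies $\alpha R(t,s)=-\chi(t,s)-\int_s^t\chi(t,t')R(t',s)\,dt'$. By the Cauchy--Schwarz and Gronwall inequalities, $\int_0^tR(t,s)^2ds\le C$ as well.

Put $y_t=\sw_t-\beta^{-1/2}\sbm_t$ and $N_t=1+\|y_t\|^2$. By \eqref{eq:resolved},
\[
\big\|\dot y_t+2y_ty_t^*y_t\big\|\le CN_t+CN_t^{1/2}\Big(\int_0^tN_s^2\,ds\Big)^{1/2}\,.
\]
For small $h>0$, functional calculus gives $\|y-2hyy^*y\|=\|y\|-2h\|y\|^3$. So the upper right derivative of $\|y_t\|$ is at most the continuous function
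\[
-2\|y_t\|^3+CN_t+CN_t^{1/2}\Big(\int_0^tN_s^2\,ds\Big)^{1/2}\,.
\]
Suppose that $t$ is the first time at which $e^{-\Lambda t}N_t$ reaches a level $L>N_0$. Then $\int_0^tN_s^2\,ds\le N_t^2/(2\Lambda)$. If $\Lambda$ and then $L$ are chosen large, the last display is negative near $t$. So $N$ decreases near $t$, which contradicts the choice of $t$.

Thus $\sw$ and $\sG$ are bounded on $[0,T_1)$. Since $\Gamma_{t,s}=2K_{t,s}+2\int_s^tR(t,t')K_{t',s}\,dt'$, Gronwall's inequality applied to \eqref{eq:mf3} shows that $V$ is bounded too. This contradicts $T_1<\infty$. \qed

\section{Gradient flow and the posterior: Proof of Theorem~\ref{thm:posterior}}\label{sec:post}
In this section constants depend only on $\kappa$, and $d\to\infty$ with $\alpha$ small and fixed. We write $\nu=1/\kappa$ and $\eta=\sqrt\alpha\log(1/\alpha)$.

Let $\Delta=WW^T-Z_*$ and $\Sigma=n^{-1}\sum_kx_kx_k^T=I+d^{-1/2}A^*\one$. Let $\bar A$ be $A$ followed by the projection on $\one^\perp$. Separating the mean of the residuals shows that \eqref{eq:uncentered} is a multiple of $\|\bar A\Delta\|_2^2+d\,\tau(\Sigma\Delta)^2$. After rescaling time, and redefining $r$ and $G$ accordingly, the flow is
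\begin{equation}\label{eq:flow}
\dot W=-(G+\mu\Sigma)W\,,\qquad r=\bar A\Delta\,,\quad G=\alpha A^*r\,,\quad\mu=\alpha d\,\tau(\Sigma\Delta)\,.
\end{equation}
The main step is the following estimate over all times.

\begin{prop}\label{prop:small}
For $\alpha$ small enough, w.h.p.,
\[
\|G_0\|+\int_0^\infty\|G_t\|\,dt\le C\sqrt\alpha\,,\qquad\int_0^\infty|\mu_t|\,dt\le C\alpha\,,\qquad\int_0^\infty\|r_t-e^{-2t}r_0\|_2\,dt\le C\eta\,.
\]
\end{prop}

As in \cite{BDG06}, we apply concentration on a set where the trajectory is Lipschitz in the disorder. Here the conclusion improves the bounds that define the set, which allows us to iterate in time.

\subsection{Deterministic bounds on the flow}
Define $\Theta u=\alpha\bar A\{A^*u,Z\}$ for $u\in\one^\perp$, as well as $h=\bar A\{\Sigma,Z\}$ and $a=2\tau(\Sigma Z\Sigma)$. By \eqref{eq:flow},
\begin{equation}\label{eq:rmu}
\dot r=-\Theta r-\mu h\,,\qquad(\alpha d)^{-1}\dot\mu=-a\mu-\alpha\langle r,h\rangle\,.
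\end{equation}
Let $\omega=((x_k)_k,\sqrt mW_0,\sqrt mW_*)$, a standard Gaussian vector, and let $\psi(y)=\min(y^2,d^{1/4})$. Let $\cD$ be the set of $\omega$ for which
\begin{gather*}
\|W_0\|,\ \|W_*\|,\ \|AZ_0\|_2,\ \|AZ_*\|_2,\ \sqrt\alpha\|A\|,\ \sqrt\alpha\|A^*\one\|,\ d^{-1/2}\max_k|x_k|\le C\,,\\
\tau(Z_0)\ge\tfrac34\,,\qquad|\tau(\Sigma\Delta_0)|\le d^{-1/2}\,,\qquad\|\Theta_0-2\|\le C\eta\,,\\
\sup_{|v|=1}\|(\psi(v\cdot x_k))_k\|_2\le C\,,\qquad\sup_{|v|=1}\sum_k\big((v\cdot x_k)^2-d^{1/4}\big)_+\le d\log^2d\,.
\end{gather*}

We claim that $\bP(\cD)\to1$. The first line and the two trace bounds follow from Lemma~\ref{lem:A} and elementary Gaussian estimates. For $\Theta_0$ we use \cite[Theorem 3.2]{ALPTb}. Suppose that $n\le D$ independent centered vectors $Y_k\in\bR^D$ have uniformly sub-exponential marginals, and that $\max_k\big||Y_k|^2/D-1\big|\to0$ in probability. Then w.h.p.\ their Gram matrix divided by $D$ is within $C\sqrt{n/D}\log(eD/n)+o(1)$ of the identity. Conditionally on $W_0$, this applies to $Y_k=\sqrt mX_kW_0$ with $D=dm$. The operator $\Theta_0$ is $2+o(1)$ times the compression of that normalized Gram matrix to $\one^\perp$.

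For the last line, fix $v$. Bernstein's inequality gives failure probability $\exp(-cn/\sqrt d)$ for the first bound. For the second, $\bE\exp(\frac14((v\cdot x_1)^2-d^{1/4})_+)=1+o(1/n)$ gives failure probability $\exp(-cd\log^2d)$. A union bound over a $d^{-3}$-net proves the claim.

On an interval $[0,t]$, we use the weighted norms
\[
|f|_*=\sup_{s\le t}e^s\|f_s\|_2\,,\qquad N(f)=\sup_{j\in\mathbb N_0}e^j\int_{[j,j+1]\cap[0,t]}\|f_s\|_2\,ds\,.
\]
Note that $\int_0^t\|f_s\|_2\,ds\le CN(f)\le C|f|_*$. Suppose that $\Theta\ge\frac32$, $a\ge1$ and $\|h\|_2\le C$ on $[0,t]$, and that forcing terms $f_1,f_2$ are added to the right sides of \eqref{eq:rmu}. Since $\alpha d\ge2$, variation of constants gives
\begin{equation}\label{eq:linear}
|r|_*\le\|r_0\|_2+CN(\mu)+CN(f_1)\,,\qquad N(\mu)\le C\big((\alpha d)^{-1}|\mu_0|+\alpha|r|_*+N(f_2)\big)\,.
\end{equation}
The next lemma is the usual kernel argument for linear convergence, as in \cite{DZPS19}.

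\begin{lem}\label{lem:det}
Let $\alpha$ be small, $\omega\in\cD$ and $\theta:=\int_0^t\|G_s\|\,ds\le2\alpha^{1/4}$. Then the conditions preceding \eqref{eq:linear} hold on $[0,t]$, and
\[
|r|_*\le C\,,\qquad N(\mu)\le C\alpha\,,\qquad\sup_{s\le t}\big(\|W_s-W_0\|+\|\Theta_s-\Theta_0\|\big)\le C(\theta+\alpha)\,.
\]
\end{lem}
\begin{proof}
The loss decreases, so $\|r\|_2+\sqrt d\,|\tau(\Sigma\Delta)|\le C$ at all times. Also $\|\Theta_s-\Theta_0\|\le2\alpha\|A\|^2\|Z_s-Z_0\|$. Hence, as long as $\|W_s-W_0\|$ is below a small constant $c$, we have $\Theta\ge\frac32$ and $a\ge1$, and $h=2r+2\bar AZ_*+o(1)$ is bounded. Then \eqref{eq:linear} gives the first two bounds, and \eqref{eq:flow} gives the third. For small $\alpha$ the level $c$ is therefore never reached.
\end{proof}

\subsection{Lipschitz dependence on the data}
Fix a large constant $L$, and take $\alpha$ so small that $L^2\alpha^{1/4}\le1$. The constants $C$ in this subsection do not depend on $L$. Define
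\[
\cG_t=\big\{\omega\in\cD:\ \|r_s\|_8\le Le^{-s}\ \text{ and }\ \|G_s\|\le L^2\sqrt\alpha\,e^{-s}\ \text{ for all }s\le t\big\}\,.
\]
Lemma~\ref{lem:det} applies on $\cG_t$. For $\omega,\omega'\in\cG_t$, we mark quantities computed from $\omega'$ by a prime, write $\delta f=f-f'$, and put $\vartheta=|\omega-\omega'|/\sqrt n$.

\begin{lem}\label{lem:lip}
For $\alpha$ small and $\omega,\omega'\in\cG_t$, we have $|\delta r|_*\le C\vartheta$.
\end{lem}
\begin{proof}
Clearly $\|\delta W_0\|_2+\|\delta W_*\|_2\le C\sqrt\alpha\,\vartheta$ and $\|(\delta A)M\|_2\le C\vartheta\|M\|$. Testing $A$ on $\sqrt d\,vv^T$ shows that $\|((v\cdot x_k)^2)_k\|_2\le C\alpha^{-1/2}$ for all unit $v$. Hence $\|\sum_ku_k^2x_kx_k^T\|\le Cn\alpha^{-1/2}\|u\|_4^2$, and likewise for $x_k'$. Writing $\delta(x_kx_k^T)=(\delta x_k)x_k^T+x_k'(\delta x_k)^T$, we deduce that
\[
\|(\delta A^*)u\|_2\le C\alpha^{-1/4}\vartheta\|u\|_4\,.
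\]
In particular, $\|\delta\Sigma\|_2\le\sqrt\alpha\,\vartheta$ for large $d$. Therefore $\|\delta r_0\|_2\le C\vartheta$ and $(\alpha d)^{-1}|\delta\mu_0|\le C\sqrt\alpha\,\vartheta$.

Let $D=\alpha^{-1/2}\sup_{s\le t}\|\delta W_s\|_2$, so that $\|\delta h\|_2+|\delta a|\le C(D+\vartheta)$. The pair $(\delta r,\delta\mu)$ solves \eqref{eq:rmu} with the forcing terms
\begin{align*}
-f_1&=\bar A\{\alpha(\delta A^*)r',Z\}+\bar A\{G',\delta Z\}+(\delta\bar A)\{G',Z'\}+\mu'\,\delta h\,,\\
-f_2&=\mu'\,\delta a+\alpha\langle r',\delta h\rangle\,.
\end{align*}
We have $\|r_s'\|_4\le Le^{-s}$, $\|G_s'\|\le\alpha^{1/4}e^{-s}$ and $N(\mu')\le C\alpha$. So $N(f_1)\le C\vartheta+C\alpha^{1/4}D$ and $N(f_2)\le C\alpha(D+\vartheta)$. By \eqref{eq:linear},
\[
|\delta r|_*\le C\vartheta+CN(\delta\mu)+C\alpha^{1/4}D\,,\qquad N(\delta\mu)\le C\sqrt\alpha\,\vartheta+C\alpha(|\delta r|_*+D)\,.
\]
Finally, $|\delta G|_*\le C\sqrt\alpha(|\delta r|_*+\vartheta)$. Since $\int_0^t(\|G_s\|+|\mu_s|)\,ds\le1$, Gronwall's inequality applied to \eqref{eq:flow} gives
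\[
D\le C\big(\vartheta+|\delta r|_*+\alpha^{-1/2}N(\delta\mu)\big)\,.
\]
For small $\alpha$, these three inequalities imply the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Suppose that $f$ is $\ell$-Lipschitz on a set $\cG$ with $\bP(\cG)\ge\frac12$, and that $\bE[f^2\one_\cG]\le\varsigma^2$. Then $\bP(\cG,|f|\le2\varsigma)\ge\frac14$. Gaussian concentration for a Lipschitz extension of $f$ therefore gives
\begin{equation}\label{eq:conc}
\bP\big(\cG,\ |f|>2\varsigma+(C+y)\ell\big)\le2e^{-y^2/2}\,.
\end{equation}
Fix $t$ with $\bP(\cG_t)\ge\frac12$. The set $\cG_t$ and the law of $\omega$ are invariant under permutations of the samples and under simultaneous rotations of $\bR^d$.

By permutation invariance and Lemmas~\ref{lem:det}--\ref{lem:lip}, \eqref{eq:conc} applies to each coordinate of $e^tr_t$ with $\varsigma,\ell\le C$. Hence $\bE[\|e^tr_t\|_8^8\one_{\cG_t}]\le C$. Apply \eqref{eq:conc} again to $\|e^tr_t\|_8$, for which $\ell=Cn^{-1/8}$. We find that on $\cG_t$, outside probability $2\exp(-n^{1/4}/2)$,
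\begin{equation}\label{eq:imp1}
\|r_t\|_8\le Ce^{-t}\,.
\end{equation}

Since $r\perp\one$, we have $v^TG_tv=\alpha\sqrt d\,\langle r_t,((v\cdot x_k)^2)_k\rangle$ for unit $v$. Put
\[
f_v=e^t\alpha\sqrt d\,\big\langle r_t,(\psi(v\cdot x_k))_k\big\rangle\,.
\]
On $\cG_t$ we have $e^t\|r_t\|_\infty\le Ln^{1/8}$. So the last condition defining $\cD$ gives $f_v-e^tv^TG_tv=o(1)$, uniformly in $v$. By rotation invariance,
\[
\bE[(v^TG_tv)^2\one_{\cG_t}]\le\bE[|G_tv|^2\one_{\cG_t}]=\bE[\|G_t\|_2^2\one_{\cG_t}]\le C\alpha e^{-2t}\,.
\]
Next, $|\psi(y)-\psi(y')|\le(\psi(y)^{1/2}+\psi(y')^{1/2})|y-y'|$. H\"older's inequality and Lemma~\ref{lem:lip} then give $|\delta f_v|\le CL\alpha\sqrt d\,\vartheta$. Thus \eqref{eq:conc} applies to $f_v$ with $\varsigma=C\sqrt\alpha$ and $\ell=CL\sqrt{\alpha/d}$. Take $y=3\sqrt d$ and a union bound over a $\frac14$-net of size $9^d$. On $\cG_t$, outside probability $e^{-d}$,
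\begin{equation}\label{eq:imp2}
\|G_t\|\le CL\sqrt\alpha\,e^{-t}\,.
\end{equation}

Choose $L\ge2C$. Then \eqref{eq:imp1}--\eqref{eq:imp2} improve the bounds defining $\cG_t$, at time $t$, by a factor of two. At $t=0$ the estimate $\|\delta r_0\|_2\le C\vartheta$ holds on all of $\cD$. So the same two arguments, in this order, show that $\bP(\cG_0)\to1$.

As long as Lemma~\ref{lem:det} applies, $|\mu|\le C\sqrt d$, and \eqref{eq:rmu} gives $\|\dot r\|_8+\|\dot G\|\le d^2$. Hence, for $t\le\log d$, the improved bounds on $\cG_t$ imply $\omega\in\cG_{t+d^{-4}}$. By induction over $d^4\log d$ steps, $\bP(\cG_{\log d})\to1$.

For $t\ge\log d$, Lemma~\ref{lem:det} gives $\|G_t\|\le\sqrt d\,\|G_t\|_2\le C\sqrt d\,e^{-t}$ as long as it applies. The integral of this bound over $[\log d,\infty)$ is $o(1)$. So on $\cG_{\log d}$ the lemma applies at all times. As $L$ is now a fixed constant, this proves the first two claims and shows that $\|\Theta_t-2\|\le C\eta$. The third claim follows by integrating $\dot r+2r=(2-\Theta)r-\mu h$.
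\end{proof}

\subsection{A statistic that separates the two laws}
\begin{proof}[Proof of Theorem~\ref{thm:posterior}]
The matrices
\[
Y=\sqrt\alpha\,A^*\bar A(Z_*-I)\,,\qquad Q=Y^2-\tau(Y^2)I
\]
are functions of the data. We will show that w.h.p.
\begin{equation}\label{eq:gap}
\tau(Z_*Q)=4\alpha\nu^2+o(1)\,,\qquad\tau(Z_\infty Q)=2\alpha\nu^2+O(\alpha\eta)\,.
\end{equation}

Let $H=\int_0^\infty G_t\,dt$ and $H_0=G_0/2$. Both $\langle\one,A\Delta_0\rangle$ and $\langle\one,A(Z_*-I)\rangle$ tend to zero. So $Y$, $Q$ and $H_0$ differ from expressions by $o(1)$ in every $L^p$, and Proposition~\ref{prop:poly} applies to them. We compute in $p\cM p$. There $\sZ_0$ and $\sZ_*=1+\mathsf q$ are free Marchenko--Pastur elements of mean one, with $\tau(\mathsf q^2)=\nu$ and $\tau(\mathsf q^3)=\nu^2$. Put $\sD_0=\sZ_0-\sZ_*$. By \eqref{eq:model}, the limits of $Q$ and $H_0$ are
\begin{align*}
\mathsf Q&=(\mathsf y^2-2\nu)+2\sqrt\alpha\{\mathsf y,\mathsf q\}+4\alpha(\mathsf q^2-\nu)\,,&\mathsf y&=\fs(\sqrt2\,\fg\mathsf q)\,,\\
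\mathsf H_0&=\mathsf x+\alpha\sD_0\,,&\mathsf x&=\tfrac12\sqrt\alpha\,\fs(\sqrt2\,\fg\sD_0)\,.
\end{align*}
Here $\tau(\mathsf y^2)=2\nu$ and $\tau(\mathsf{xy})=-\sqrt\alpha\,\nu$. Thus $\tau(\sZ_*\mathsf Q)=4\alpha\tau(\mathsf q^3)$, which is the first half of \eqref{eq:gap}.

Let $U$ solve $\dot U=-GU$ with $U_0=I$. Since $\|\Sigma-I\|=o(1)$,
\[
Z_\infty=e^{-2\int_0^\infty\mu_t\,dt}\,U_\infty Z_0U_\infty^T+o(1)\,,
\]
and the scalar factor is $1+O(\alpha)$. Proposition~\ref{prop:small} gives $\int_0^\infty\|G_t-e^{-2t}G_0\|_2\,dt\le C\sqrt\alpha\,\eta$. So the second term of the Dyson series for $U_\infty$ is within $C\alpha\eta$ of $H_0^2/2$ in $L^2$, and the later terms have total norm $O(\alpha^{3/2})$. Hence, in $L^2$,
\begin{equation}\label{eq:dyson}
U_\infty Z_0U_\infty^T=Z_0-\{H,Z_0\}+\tfrac12\{H_0,\{H_0,Z_0\}\}+O(\alpha\eta)\,.
\end{equation}
To replace $H$ by $H_0$ in the linear term, write
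\[
\tau(\{H-H_0,Z_0\}Q)=\alpha\Big\langle\int_0^\infty(r_t-e^{-2t}r_0)\,dt,\ A\{Z_0,Q\}\Big\rangle\,.
\]
The map $\fs^*$ annihilates the terms of $\{\sZ_0,\mathsf Q\}$ that are even in $\mathsf y$, and the remaining term is $O(\sqrt\alpha)$. So $\|\sA\{\sZ_0,\mathsf Q\}\|\le C$ by \eqref{eq:model}, and the last display is $O(\alpha\eta)$ w.h.p.

We evaluate the three terms of \eqref{eq:dyson} against $\mathsf Q$. First, $\tau(\sZ_0\mathsf Q)=0$, because $\sZ_0$ is free from $\mathsf Q$. Next, by \eqref{eq:SD},
\[
\tau(\{\mathsf x,\sZ_0\}\mathsf Q)=4\sqrt\alpha\,\tau(\mathsf{xy})\big[\tau(\sZ_0\mathsf q)+\tau(\sZ_0)\tau(\mathsf q)\big]=0\,,\qquad\alpha\tau(\{\sD_0,\sZ_0\}\mathsf Q)=O(\alpha^2)\,.
\]
Finally, each of $\mathsf x^2\sZ_0$, $\mathsf x\sZ_0\mathsf x$ and $\sZ_0\mathsf x^2$ has trace $\tau(\mathsf{xy})^2\tau(\sZ_0)=\alpha\nu^2$ against $\mathsf y^2-2\nu$. Therefore
\[
\tfrac12\tau\big(\{\mathsf H_0,\{\mathsf H_0,\sZ_0\}\}\mathsf Q\big)=2\alpha\nu^2+O(\alpha^{3/2})\,,
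\]
which completes the proof of \eqref{eq:gap}. For small $\alpha$, the data-dependent set $\{Z:\tau(ZQ)<3\alpha\nu^2\}$ thus contains $Z_\infty$ and not $Z_*$, w.h.p. This proves the first assertion of the theorem.

For the second, truncate the eigenvalues of $Q$ at a constant larger than $\|\mathsf Q\|$. This changes $Q$ by $o(1)$ in $L^2$, so \eqref{eq:gap} still holds. Consider the data-measurable event that $\|A\|\le C\alpha^{-1/2}$ and $\|\Sigma-I\|\le\frac12$. On this event, monotonicity of the loss gives $\tau(Z_\infty)\le C(\|Z_0\|+\|Z_*\|)$ for large $d$. Hence $\tau((Z_*-Z_\infty)Q)$ is uniformly integrable there, and we may take conditional expectations in \eqref{eq:gap}. We obtain, w.h.p.,
\[
\|\hat Z-\bar Z\|_2\ge\frac{\tau((\hat Z-\bar Z)Q)}{\|Q\|_2}\ge\frac{2\alpha\nu^2-C\alpha\eta}{2\nu+C\sqrt\alpha}\ge\frac{\alpha\nu}{\sqrt2}
\]
for $\alpha$ small. Since $\bar Z$ is a function of the data, $\bE\|\bar Z-Z_*\|_2^2-\bE\|\hat Z-Z_*\|_2^2=\bE\|\hat Z-\bar Z\|_2^2$, and the claim follows.
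\end{proof}

\end{document}
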